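\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{algorithm}{Algorithm}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Kbar}{\overline{K}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\fa}{\mathfrak{a}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
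\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Computing the endomorphism ring of a Jacobian of arbitrary genus over a number field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a deterministic algorithm that decides whether the Jacobian of a curve over a number field $K$ has complex multiplication over $K$, and if so computes its endomorphism ring, in time polynomial in the length $s$ of the input. Neither the genus nor the field is fixed, and no conjecture is assumed. More generally, we compute the ring of $K$-endomorphisms of any Jacobian in time $s^{O(n)}$, where $n$ is the largest dimension of an absolutely irreducible constituent of its Tate module. For simple Jacobians we compute the endomorphism algebra, and test for isogeny, in polynomial time for every $n$. The proofs rest on a new approximation theorem for periods whose dependence on the dimension is polynomial.
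\end{abstract}

\maketitle

\section{Introduction}

Let $C$ be a curve of genus $g\ge1$ over a number field $K$, and let $J$ be its Jacobian. The ring $\End_K(J)$ of endomorphisms defined over $K$ governs the decomposition of $J$, of its Galois representations, and of its $L$-function. We say that $J$ has \emph{complex multiplication} (CM) over $K$ if $\End^0_K(J):=\End_K(J)\otimes\Q$ contains a commutative semisimple algebra of dimension $2g$. For $g=1$, Cremona and Sutherland \cite{CS} gave fast algorithms to detect CM and to identify the order. Their two problems make sense in every genus.

\smallskip
\noindent\textbf{Problem 1:} Given $C$, decide whether $J$ has CM.

\smallskip
\noindent\textbf{Problem 2:} Compute the endomorphism ring of $J$.
\smallskip

The input consists of a field $K=\Q(\alpha)\subset\C$, given by the minimal polynomial of an algebraic integer $\alpha$, and an absolutely irreducible $f\in\Z[\alpha][x,y]$ defining a plane model of $C$, possibly singular. Polynomials are written densely, and $s\ge2$ is the total number of bits. An endomorphism is returned as a pair of matrices, giving its action on $H_1(C(\C),\Z)$ and on the tangent space of $J$. All implied constants are absolute.

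It is easy to \emph{guess} the answers from a numerical period matrix. The difficulty is to prove that a relation among periods which holds to many digits holds exactly. The existing ways of doing so, reviewed in Section~\ref{sec:old}, come with no bound that is polynomial in $g$.

Let $n(J)\le 2g$ be the largest dimension of an irreducible constituent of the Galois representation $V_\ell(J)\otimes\overline{\Q}_\ell$. It does not depend on $\ell$, and it equals $1$ exactly when $J$ has CM over $K$ (see \S\ref{sub:periods}).

\begin{theorem}\label{thm:ring}
Algorithm~\ref{alg:ring} computes $\End_K(J)$ deterministically in time $s^{O(n(J))}$. Given also an integer $n\ge1$, one can decide in time $s^{O(n)}$ whether $n(J)\le n$.
\end{theorem}

\begin{corollary}\label{cor:CM}
Each of the following can be done deterministically in time $s^{O(1)}$.
\begin{enumerate}[(a)]
\item Decide whether $J$ has CM over $K$, and if so compute $\End_K(J)$ and $\End_{\Kbar}(J)$.
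\item Decide whether $J_{\Kbar}$ is simple and has CM, and if so compute $\End_{\Kbar}(J)$.
\item For $K=\Q$, decide whether $J$ is a quotient of some $J_1(N)$, and if so compute $\End_\Q(J)$.
\end{enumerate}
\end{corollary}

For simple Jacobians no bound on $n(J)$ is needed.

\begin{theorem}\label{thm:simple}
If $J$ is simple over $K$, then structure constants for the algebra $\End_K^0(J)$ can be computed deterministically in time $s^{O(1)}$. Given two curves whose Jacobians are simple over $K$, one can decide in the same time whether these are isogenous over $K$.
\end{theorem}

Our strategy is to show that a numerically computed endomorphism algebra needs no further verification once the precision is high enough. This follows from the next theorem, in which $t_H$ is the tangent space of $H$ and $\chi(H)$ is the covolume of its period lattice. Lengths and heights are defined in Section~\ref{sec:background}.

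\begin{theorem}\label{thm:approx}
There is an absolute constant $c$ with the following property. Let $G$ be a principally polarized abelian variety of dimension $N$ over a number field $K\subset\C$, and let $B\ge2$ be an integer that bounds $N$, $[K:\Q]$ and the Faltings height $h_F(G)$. Let $W\subseteq t_G$ be spanned by $K$-rational vectors of height at most $B$, let $u$ be a period with $|u|\le B$, and let $k\ge1$ be an integer. If
\[
\dist(u,W)\le\exp(-B^{ck}),
\]
then $u\in t_H$ for an abelian subvariety $H\subseteq G$, defined over $K$, such that
\[
\dim(W\cap t_H)\ge(1-1/k)\dim H\qquad\text{and}\qquad\chi(H)\le B^{cN}.
\]
\end{theorem}

The point is that for fixed $k$ the precision $B^{ck}$ is polynomial in the dimension. The usual proofs of such estimates use a zero estimate, which loses a factor exponential in $N$. We use an interpolation statement instead, and its losses are polynomial.

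We do not obtain polynomial time for Problem 2 on all inputs. The case that remains is a Jacobian that appears to have constituents of very different dimensions (Remark~\ref{rem:limits}). The exponents in our bounds are large, and we have not implemented the algorithms.

\section{Theoretical background}\label{sec:background}

\subsection{Abelian varieties and their periods}\label{sub:periods}

Put $d=[K:\Q]$. For an abelian variety $A/K$ we write $t_A$ for the complex tangent space with its $K$-structure, $\Lambda_A\subset t_A$ for the period lattice, and $V_A=\Lambda_A\otimes\Q$. The inclusion of $\Lambda_A$ extends to the \emph{period map} $\Pi\colon V_A\otimes\C\to t_A$, which identifies $V_A\otimes\R$ with $t_A$.

A polarization gives a hermitian form $\langle\cdot,\cdot\rangle$ on $t_A$, linear in the first variable, whose imaginary part is integral on $\Lambda_A$. We write $|\cdot|$ for its norm. For an abelian subvariety $H$, the covolume $\chi(H)$ of $\Lambda_H$ is the number of sections of the restricted polarization, and $\chi(0)=1$. We use three standard facts.
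\begin{itemize}
\item As for any primitive sublattices, $\chi(H_1+H_2)\,\chi((H_1\cap H_2)^0)\le\chi(H_1)\chi(H_2)$.
\item The orthogonal projector onto $t_H$, multiplied by $\chi(H)^2$, is an endomorphism of $A$. It is defined over $K$ if $H$ is.
\item (Zarhin's trick \cite[\S16]{Milne}.) There is a $K$-isogeny $A^8\to Z$ of degree $\chi(A)^8$, where $Z$ has a principal polarization that pulls back to the product polarization.
\end{itemize}

Let $\CC(A)$ be the commutant of $\End^0_K(A)$ in $\End(V_A)$. The two algebras are semisimple, each is the commutant of the other, and they have the same center. The \emph{degree} of a simple algebra is the square root of its dimension over its center. By Faltings' theorem \cite{Faltings}, $\CC(A)\otimes\Q_\ell$ is the algebra spanned by the Galois action. Hence $n(A)$ is the largest degree of a simple component of $\CC(A)$, and $n(A)=1$ if and only if $A$ has CM over $K$.

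The following device is due to Masser and W\"ustholz \cite{MW}.

\begin{lemma}\label{lem:taut}
Let $(\lambda_j)$ be a basis of $V_A$ consisting of periods, let $G=A^{2\dim A}$, and let $u=(\lambda_j)\in\Lambda_G$. Identify $V_G$ with $\End(V_A)$ by $X\mapsto(X\lambda_j)$. The smallest abelian subvariety $G_u\subseteq G$ defined over $K$ with $u\in t_{G_u}$ has $V_{G_u}=\CC(A)$. In particular $\dim G_u=\frac12\dim\CC(A)$.
\end{lemma}
\begin{proof}
Every abelian subvariety of $G$ over $K$ is the identity component of the common kernel of some $K$-homomorphisms $G\to A$. Such a homomorphism is a tuple $(\phi_j)$ in $\End_K(A)$, and it kills $u$ when $\sum\phi_j\lambda_j=0$. The vectors $X\lambda_j$ satisfy all these relations if and only if $X$ is $\End^0_K(A)$-linear.
\end{proof}

\subsection{Heights}\label{sub:heights}

A polarization gives a norm on $t_A$ at each archimedean place. At a finite place we use the norm defined by the Lie algebra of a semistable model, over a finite extension. Homomorphisms do not increase the finite norms. Sums over the places $v$ of a number field $F$ carry the weights $[F_v:\Q_v]/[F:\Q]$, and Arakelov degrees $\widehat\deg$ and slopes $\hat\mu$ are normalized in the same way. The \emph{height} of a vector is $h(w)=\sum_v\log\max(1,\|w\|_v)$. We need the following results, in which $a=\dim A$.

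\smallskip\noindent
\textbf{(H1)} We have $h_F(A)\ge-O(a)$ (Bost; see \cite[\S1]{Pazuki}). For a principal polarization, $\widehat\deg\,t_A=-h_F(A)+O(a)$ by the definition of $h_F$. Thus $h_F(A)\le\sum h(w_i)+O(a)$ for any algebraic basis $(w_i)$ of $t_A$.

\smallskip\noindent
\textbf{(H2)} For a principal polarization, every nonzero period at every embedding of $K$ has length at least $\rho$, where $\rho^{-2}=14d\max(1,h_F(A),\log a!)$ \cite[Th.~1.1]{GR}. The lattice $\Lambda_A$ is isometric to its dual, so by transference \cite{Ban} the space $V_A$ has a basis of periods of length at most $2a/\rho$.

\smallskip\noindent
\textbf{(H3)} Let $\LL$ be a symmetric ample line bundle on $A$, rigidified at $0$. Over a finite extension, $(A,\LL)$ has a \emph{Moret-Bailly model} on which any given finite set of algebraic points extends to sections. This is a smooth semistable group scheme with an extension of $\LL$ that induces the canonical metrics. Let $\EE(A,\LL)$ be its module of global sections, with the $L^2$ norms for the canonical metrics and the Haar probability measures. Then $\EE(A,\LL)$ is independent of the model up to base change, it is semistable, and
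\[
\hat\mu(\EE(A,\LL))=-\tfrac12h_F(A)+\tfrac14\log h^0(A,\LL)+O(a).
\]
See \cite[Th.~4.2]{Bost1} and \cite[Thm.~4.10]{Bost2}, or the summary in \cite[\S3]{Pazuki}. Since every algebraic point lies on some model, the norm of a section at a finite place is the supremum of its canonical norms at algebraic points.

\subsection{Interpolation}\label{sub:interp}

Let $G$ be a polarized complex abelian variety of dimension $N$, and let $\LL$ have Riemann form $D\langle\cdot,\cdot\rangle$. The sections of $\LL$ are the entire functions $\theta$ on $t_G$ with
\begin{equation}\label{eq:theta}
\theta(x+\lambda)=\psi(\lambda)\exp\bigl(\pi D\langle x,\lambda\rangle+\tfrac12\pi D|\lambda|^2\bigr)\theta(x)\qquad(\lambda\in\Lambda_G),
\end{equation}
where $|\psi(\lambda)|=1$. The canonical norm of $\theta$ at $x$ is $|\theta(x)|e^{-\pi D|x|^2/2}$.

Let $H$ be an abelian subvariety, and let $\Theta_H=H^0(H,\LL)$ with its $L^2$ norm. For $z\in t_H^\perp$ the function $\theta[z]\colon y\mapsto\theta(y+z)$ on $t_H$ lies in $\Theta_H$. We identify the tangent space of $Q=G/H$ with $t_H^\perp$. The hermitian form on it defines an ample $\Q$-divisor class $L_Q$, and covolumes $\chi(Y)$ for abelian subvarieties $Y\subseteq Q$. If $\tilde Y\subseteq G$ is the preimage of $Y$, then $\chi(Y)=\chi(\tilde Y)/\chi(H)$.

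The link between interpolation on algebraic groups and Seshadri constants is due to Fischler and Nakamaye \cite{FN}, and the differentiation argument below is of the kind used in \cite{Nakamaye}. We need a version for derivatives along a subspace, with explicit dependence on $N$.

\begin{proposition}\label{prop:interp}
Let $W'\subseteq t_H^\perp$ have dimension $m\ge1$. Let $S>m$ and $D_0$ be positive integers such that
\begin{equation}\label{eq:noobs}
\chi(Y)\,D_0^{\dim Y}\ge S^{\dim(W'\cap t_Y)}\quad\text{for every abelian subvariety }Y\subseteq Q.
\end{equation}
Put $T=S-m$ and suppose that $D=4ND_0$. Then every polynomial map $W'\to\Theta_H$ of degree at most $T$ is the Taylor polynomial of order $T$ of $z\mapsto\theta[z]$ for some $\theta\in H^0(G,\LL)$.
\end{proposition}
\begin{proof}
Choose linear coordinates $z_1,\dots,z_m,y_1,\dots,y_t$ on $t_Q$ with $W'=\{y=0\}$. Let $\fa\subset\OO_Q$ be the ideal, cosupported at $0$, that is generated there by the $y_i$ and the monomials of degree $S$ in the $z_j$. For an irreducible curve $\Gamma\subseteq Q$ through $0$, let $\ord_\Gamma\fa$ be the sum of the orders of $\fa$ on the branches of $\Gamma$ at $0$. We first show that
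\begin{equation}\label{eq:seshadri}
\ord_\Gamma\fa\le3D_0\,(L_Q\cdot\Gamma).
\end{equation}

Let $Y$ be the abelian subvariety generated by $\Gamma$, and put $n=\dim Y$ and $m_Y=\dim(W'\cap t_Y)$. Choose linear coordinates on $t_Y$ of which $n-m_Y$ vanish on $W'\cap t_Y$. Give these weight $1$ and the others weight $1/S$. By translation this defines the weighted order of a section at any point of $Y$. A germ of weighted order at least $\kappa$ at $0$ vanishes on $\Gamma$ to total order at least $\kappa\ord_\Gamma\fa$.

Let $\ell$ be large and sufficiently divisible, and put $\kappa=n\ell/(3D_0)$. The number of monomials of weight less than $\kappa$ is asymptotic to $\kappa^nS^{m_Y}/n!$. By \eqref{eq:noobs} and $n!>(n/3)^n$, it is less than $\ell^n\chi(Y)$. So a line bundle of class $\ell L_Q$ on $Y$ has a section $\sigma\ne0$ of weighted order at least $\kappa$ at $0$.

Put $\eta=\ell(L_Q\cdot\Gamma)/\ord_\Gamma\fa$, and suppose that $\sigma$ has weighted order at least $\kappa'$ at a point $x$. Among the derivatives of $\sigma$, in local trivializations, that do not vanish identically on $x+\Gamma$, choose one of least weight $\beta$. By Leibniz's rule and minimality, it restricts to a global section of the line bundle on $x+\Gamma$. This section has $\ell(L_Q\cdot\Gamma)$ zeros on the normalization, and at least $(\kappa'-\beta)\ord_\Gamma\fa$ of them lie over $x$. Hence $\beta\ge\kappa'-\eta$, that is, $\sigma$ has weighted order at least $\kappa'-\eta$ at every point of $x+\Gamma$. The sum of $n$ copies of $\Gamma$ is $Y$, so $\sigma$ has weighted order at least $\kappa-n\eta$ everywhere. Therefore $\kappa\le n\eta$, which is \eqref{eq:seshadri}.

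Let $\tilde Q\to Q$ be a log resolution of $\fa$ that is an isomorphism away from $0$, and write $\fa\OO_{\tilde Q}=\OO(-E)$. We omit pullbacks from the notation. The class $3D_0L_Q-E$ is nef: it is nonnegative on contracted curves, and on the other curves by \eqref{eq:seshadri}. If $L$ is the polarization of $G$, then $L-L_Q$ is nef, because its hermitian form is semipositive. As $t+1\le N$, the class
\[
DL-(t+1)E=\bigl(D-3(t+1)D_0\bigr)L+3(t+1)D_0(L-L_Q)+(t+1)(3D_0L_Q-E)
\]
is nef and big on the smooth variety $G\times_Q\tilde Q$. The Kawamata--Viehweg vanishing theorem \cite[Thm.~4.3.1]{Laz} and the Leray spectral sequence give $H^1(G,\JJ\LL)=0$, where $\JJ$ is the pullback to $G$ of the multiplier ideal $\JJ(\fa^{t+1})$. So $H^0(G,\LL)$ surjects onto $H^0(G,\LL/\JJ\LL)$.

By Howald's formula \cite[Thm.~9.3.27]{Laz}, $\JJ(\fa^{t+1})$ is generated at $0$ by the monomials $z^\tau y^\gamma$ with $(|\tau|+m)/S+|\gamma|+t>t+1$. All its elements therefore vanish on $W'$ to order greater than $T$. A polynomial map $W'\to\Theta_H$ extends to one on $t_H^\perp$, and so defines a holomorphic section of $\LL$ near $H$. Any global section congruent to it modulo $\JJ$ has the required Taylor polynomial.
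\end{proof}

\subsection{Periods close to an algebraic subspace}

We now prove Theorem~\ref{thm:approx}. The choice of $H$ follows Philippon and Waldschmidt \cite{PW}, and the determinant is estimated by Bost's slope method \cite{Bost1}. Because the evaluation map is \emph{onto}, we can contradict the product formula by showing that it is close to a map of half the rank.

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
We may assume $k\le N+1$, since for $k=N+1$ the conclusion already says $t_H\subseteq W$. Let $c_1$ be a large absolute integer, take $c=2c_1$, and put
\[
P=B^{c_1},\qquad S=P^k,\qquad D_0=P^{k-1},\qquad D=4ND_0,\qquad\Delta=B^{c_0}S\log P.
\]
Here $c_0$ is a sufficiently large absolute constant. Neither $c_0$ nor any implied constant depends on $c_1$. The hypothesis reads $\dist(u,W)\le\varepsilon:=e^{-S^2}$.

\emph{Step 1: the subvariety.} For abelian subvarieties $H$ of $G_{\Kbar}$ put
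\[
\Phi(H)=\chi(H)\,D_0^{\dim H}S^{-\dim(W\cap t_H)}.
\]
These numbers are positive and have bounded denominators, so $\Phi$ has a minimum. We have $\Phi(H_1+H_2)\,\Phi((H_1\cap H_2)^0)\le\Phi(H_1)\Phi(H_2)$, so there is a unique largest minimizer $H$. It is defined over $K$ because $\Phi$ is Galois invariant. From $\Phi(H)\le\Phi(0)=1$ we get
\[
k\dim(W\cap t_H)\ge(k-1)\dim H\qquad\text{and}\qquad\chi(H)\le P^N.
\]
It remains to prove that $u\in t_H$.

Suppose not, and write $u=u_0+u_1$ with $u_0\in t_H$ and $0\ne u_1\in t_H^\perp$. Since $\chi(H)^2u_1$ is a period, (H2) gives $|u_1|\ge B^{-O(1)}P^{-2N}$, which exceeds $4\varepsilon$. Let $W'$ be the projection of $W$ to $t_H^\perp$. Then $\dist(u_1,W')\le\varepsilon$, so $m=\dim W'\ge1$. The inequalities $\Phi(\tilde Y)\ge\Phi(H)$ are exactly \eqref{eq:noobs}. Put $T=S-m\ge S/2$.

\emph{Step 2: the determinant.} Let $\LL$ be the $(D/2)$-th power of the pullback of the Poincar\'e bundle by the graph of the polarization. It is symmetric, rigidified, defined over $K$, and has Riemann form $D\langle\cdot,\cdot\rangle$. Put $\EE=\EE(G,\LL)$ and $\EE_H=\EE(H,\LL|_H)$, over a common finite extension of $K$. Among the vectors spanning $W$ choose $w_1,\dots,w_m$ whose projections $w_i'$ form a basis of $W'$, and regard them as invariant vector fields.

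Let $\EE_j\subseteq\EE$ consist of the sections whose derivatives $w^\tau\theta$ vanish on $H$ for all $|\tau|<j$. The restrictions of the $w^\tau\theta/\tau!$ to $H$ define maps
\[
\ev_j\colon\EE_j/\EE_{j+1}\longrightarrow\bigoplus_{|\tau|=j}\EE_H.
\]
At an archimedean place these are the graded pieces of the map $\ev$ that sends $\theta$ to the Taylor coefficients, of order at most $T$, of $(\zeta_i)\mapsto\theta[\sum\zeta_iw_i']$. Replacing $w_i$ by $w'_i$ does not affect the leading coefficients, since $w_i-w_i'$ is tangent to $H$. By Proposition~\ref{prop:interp}, the $\ev_j$ with $j\le T$ are isomorphisms on generic fibers. Let $r=\binom{T+m}{m}\dim\Theta_H$ be their total rank, and put $\delta_v=\prod_{j\le T}\|\det\ev_j\|_v$. As $\EE$ is semistable, the product formula gives
\[
\sum_v\log\delta_v=\widehat\deg(\EE/\EE_{T+1})-r\hat\mu(\EE_H)\ge r\bigl(\hat\mu(\EE)-\hat\mu(\EE_H)\bigr).
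\]
By (H1), (H3) and $h^0(H,\LL)\le(PD)^N$, it follows that
\begin{equation}\label{eq:lower}
\sum_v\log\delta_v\ge-O(\Delta)\,r.
\end{equation}

\emph{Step 3: bounds at all places.} Let $v$ be finite. An integral tangent vector defines a derivation on every Moret-Bailly model. Working on a model that contains a given point of $H$, and using the last sentence of (H3), we find
\[
\|\ev_j\|_v\le|j!|_v^{-1}\prod_i\max(1,\|w_i\|_v)^j.
\]
So the finite places contribute at most $rT(\log T+NB)=O(\Delta)\,r$ to \eqref{eq:lower}.

Let $v$ be archimedean. Since $\ev$ is block triangular, $\delta_v$ is the product of its $r$ singular values. By (H2), a ball of radius $B^{-O(1)}$ embeds in $G(\C)$, which has volume $1$. The mean value inequality then gives
\begin{equation}\label{eq:growth}
\|\theta[z]\|\le e^{O(\Delta)}e^{\pi D|z|^2/2}\|\theta\|\qquad(z\in t_H^\perp).
\end{equation}
Also $\log\|w_i\|_v\le B^2$. By Cauchy's inequalities, every singular value is at most $e^{O(\Delta)}$.

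\emph{Step 4: the places above the given embedding.} Put $\rho=|u_1|\le B$, and write $z\in t_H^\perp$ as $\zeta u_1/\rho+z'$ with $z'\perp u_1$. Define an operator $U$ on $\Theta_H$ by
\[
(U\vartheta)(y)=\psi(u)\exp\bigl(\pi D\langle y,u_0\rangle-\tfrac12\pi D|u_0|^2\bigr)\,\vartheta(y-u_0).
\]
It preserves $\Theta_H$ because $\im\langle u_0,\lambda\rangle=\im\langle u,\lambda\rangle\in\Z$ for $\lambda\in\Lambda_H$. It is unitary because it translates the canonical norm. For $\|\theta\|\le1$ put $F(\zeta,z')=e^{-\pi D\zeta^2/2}\theta[z]$. From \eqref{eq:theta} with $\lambda=u$, and from \eqref{eq:growth}, we get
\[
F(\zeta+\rho,z')=UF(\zeta,z'),\qquad\|F(\zeta,z')\|\le e^{O(\Delta)}\exp\bigl(\pi D(\im\zeta)^2+\tfrac12\pi D|z'|^2\bigr).
\]
In an orthonormal eigenbasis of $U$, each coordinate of $F$ therefore has a Fourier expansion $\sum_\xi a_\xi(z')e^{2\pi i\xi\zeta}$. Here $\xi$ runs over a real coset of $\rho^{-1}\Z$ that does not depend on $\theta$. Integrating along $\im\zeta=-\xi/D$ gives $|a_\xi(z')|\le e^{O(\Delta)-\pi\xi^2/D}$ for $|z'|\le1$.

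Put $\Xi=T/(8NB)$ and $\Omega=\pi\Xi^2/(2D)$. For large $c_1$ we have
\[
\Xi\ge4D\qquad\text{and}\qquad SP/B^{O(1)}\le\Omega\le S^2.
\]
Let $\theta^\flat[z]$ be obtained from $\theta[z]$ by discarding the terms with $|\xi|>\Xi$. For those terms $2\pi|\xi|\le\pi\xi^2/(2D)$, so
\[
\|\theta[z]-\theta^\flat[z]\|\le e^{O(\Delta)-\Omega}\qquad(|z|\le1).
\]

Let $u_1'$ be the orthogonal projection of $u_1$ to $W'$, and define $\iota\colon W'\to t_H^\perp$ by
\[
\iota(z)=z+\frac{\langle z,u_1'\rangle}{|u_1'|^2}\,(u_1-u_1').
\]
Then $u_1\in\iota(W')$ and $|\iota(z)-z|\le2\varepsilon|z|/\rho$. Let $\ev^\flat(\theta)$ be the list of Taylor coefficients, of order at most $T$, of $(\zeta_i)\mapsto\theta^\flat[\iota(\sum\zeta_iw_i')]$. By \eqref{eq:growth}, the bound just proved, and Cauchy's inequalities,
\[
\|\ev-\ev^\flat\|\le e^{O(\Delta)}(e^{-\Omega}+\varepsilon)\le e^{O(\Delta)-\Omega}.
\]
On $\iota(W')$, each coordinate of $\theta^\flat$ is a sum of at most $2\Xi\rho+1$ terms. Each term is a fixed function of $\zeta$ times a holomorphic function of $z'$, and $z'$ ranges over a space of dimension at most $m-1$. Hence
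\[
\operatorname{rank}\ev^\flat\le(2\Xi\rho+1)\binom{T+m-1}{m-1}\dim\Theta_H\le\Bigl(\frac{T}{4N}+1\Bigr)\frac{m}{T+m}\,r\le\frac r2.
\]
So at least $r/2$ singular values of $\ev$ are at most $e^{O(\Delta)-\Omega}$.

All the data in Step 4 are the same at every place above the given embedding of $K$, and these places have total weight at least $1/B$. Thus $\sum_v\log\delta_v\le O(\Delta)r-r\Omega/(2B)$. Comparing with \eqref{eq:lower} gives $P\le B^{O(1)}\log P$, which is false when $c_1$ is large.
\end{proof}

\subsection{Periods of Jacobians}

Call an integer, or a vector or matrix over $\Q$ or $K$, \emph{small} if it has $s^{O(1)}$ bits. An element of $K$ is small if and only if its Weil height is $s^{O(1)}$. Linear algebra and polynomial factorization preserve smallness. From now on we abbreviate $t_J$, $\Lambda_J$, $V_J$ and $\CC(J)$ to $t$, $\Lambda$, $V$ and $\CC$. Everything below applies equally to a product of two Jacobians.

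The next proposition assembles standard techniques; compare \cite{BSZ,CE}.

\begin{proposition}\label{prop:periods}
In time $s^{O(1)}$ one can compute a $K$-rational basis $\partial_1,\dots,\partial_g$ of $t$, and a basis of $\Lambda$ with its intersection matrix, having the following properties.
\begin{enumerate}[(1)]
\item The matrix of $\Pi$ has entries at most $\exp(s^{O(1)})$, and it can be computed to $p$ bits in time $(s+p)^{O(1)}$.
\item At each archimedean place, the norm on $t$ agrees with the coordinate norm up to a factor $\exp(s^{O(1)})$. At the given embedding the same holds on $V\otimes\R$.
\item At each finite place, $\|\partial_i\|_v\le1$.
\end{enumerate}
In particular $h_F(J)\le s^{O(1)}$.
\end{proposition}
\begin{proof}
After a small linear change of variables and a rescaling, $f$ has integral coefficients, total degree $m$, and leading term $y^m$. Every regular differential has the form $\omega=q\,dx/f_y$ with $\deg q\le m-3$. Regularity is a system of linear conditions on $q$, read off from $m^{O(1)}$ terms of the Puiseux expansions above infinity and above the set $\Sigma$ of roots of the discriminant of $f$. These can be computed in polynomial time \cite{Chistov,Walsh}. Take a basis $(\omega_i)$ of solutions in reduced echelon form, and let $(\partial_i)$ be the dual basis. Then $\partial_i(\omega)$ is one of the coefficients of $q$.

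(1) The points of $\Sigma$ have absolute value at most $\exp(s^{O(1)})$ and mutual distances at least $\exp(-s^{O(1)})$. Cut a large rectangle by parallel lines so that each cell contains one point of $\Sigma$. We can do this with small vertices, and with all edges at distance at least $\exp(-s^{O(1)})$ from $\Sigma$. Subdivide each edge in geometric progression about the points nearest to the elements of $\Sigma$. This gives $s^{O(1)}$ segments, each shorter than a quarter of its distance to $\Sigma$.

Around the midpoint of a segment take the disc whose radius is half that distance. On it the branches $y(x)$ and the functions $\omega_i/dx$ are holomorphic and bounded by $\exp(s^{O(1)})$, and distinct branches differ by at least $\exp(-s^{O(1)})$. This holds because the product of the values of $f_y$ on the branches is the discriminant, up to sign. So $O(p)+s^{O(1)}$ Taylor coefficients suffice to continue the branches and to integrate along the segment. The usual recursion computes them with a loss of $s^{O(1)}$ bits per coefficient.

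The curve $C(\C)$, punctured above $\Sigma\cup\{\infty\}$, retracts onto the preimage of our graph. From this ribbon graph, linear algebra over $\Z$ gives a basis of $\Lambda$ with small coefficients, and its intersection matrix.

(2) The norm on $t$ is dual to the $L^2$ norm on differentials. Applying (1) at any embedding, together with Riemann's bilinear relations, gives $\|\omega_i\|\le\exp(s^{O(1)})$. Conversely, choose $m$ small integers $x_0$ at distance at least $2$ from $\Sigma$. The mean value inequality bounds $q/f_y$ at all points above each $x_0$ by $O(\|\omega\|)$. Lagrange interpolation, first in $y$ and then in $x$, bounds the coefficients of $q$ by $\exp(s^{O(1)})\|\omega\|$. This proves the claim for $t$. The claim for $V\otimes\R$ follows, since $\Lambda$ has covolume $1$.

(3) Extend $K$ so that $C$ has a regular semistable model. The integral differentials are the sections of its dualizing sheaf. They remain sections of the dualizing sheaf on a blowup on which $x$ defines a morphism to $\mathbb P^1$. Let $\OO\subset K(x)$ be the Gauss valuation ring at $v$. The trace map of duality shows that, for $\omega$ integral, $\tr(b\,\omega/dx)\in\OO$ for every $b\in\OO[y]$. The trace dual of $\OO[y]$ is $f_y^{-1}\OO[y]$, so $q$ has $v$-integral coefficients.

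The last assertion follows from (H1).
\end{proof}

\subsection{Explicit bounds}

The following bound is known \cite{MW,GR2}. We deduce it from Theorem~\ref{thm:approx} in the form we need.

\begin{proposition}\label{prop:small}
Let $K'/K$ have degree at most $2g$. Then $\End^0_{K'}(J)$ has a basis whose matrices on $V$ are small. If $K'=K$, their matrices on $t$ are small too.
\end{proposition}
\begin{proof}
By (H2), $V$ has a basis of periods $\lambda_j$ of length $s^{O(1)}$. Form $G$, $u$ and $G_u$ over $K'$ as in Lemma~\ref{lem:taut}, and put $\chi=\chi(G_u)$. Applying $\chi^2$ times the projector to the given basis of $t_G$ shows that $W=t_{G_u}$ is spanned by vectors of height at most $s^{O(1)}+2\log\chi$. Theorem~\ref{thm:approx} with $k=\dim G+1$ gives $H$ with $u\in t_H\subseteq W$, so $H=G_u$. Therefore
\[
\log\chi\le2cg^2\log(s^{O(1)}+2\log\chi),
\]
and $\log\chi\le s^{O(1)}$. By (H2) and Minkowski's second theorem, $V_{G_u}$ has a basis of periods of length at most $\exp(s^{O(1)})$. So the commutant of $\End^0_{K'}(J)$ has a small basis, and hence so does $\End^0_{K'}(J)$.

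Now let $\phi\in\End_K(J)$ be small on $V$. Its operator norm on $t$ is at most $1$ at finite places. It is the same at all archimedean places, being determined by the eigenvalues of $\phi^\dagger\phi$, where $\dagger$ is the Rosati involution. So the entries of its matrix on $t$ are at most $\exp(s^{O(1)})$ at archimedean places. By Cramer's rule they are at most $\|\partial_1\wedge\dots\wedge\partial_g\|_v^{-1}$ at a finite place $v$. Finally, by (H1),
\[
-\sum_{v\nmid\infty}\log\|\partial_1\wedge\dots\wedge\partial_g\|_v=\widehat\deg\,t+\sum_{v\mid\infty}\log\|\partial_1\wedge\dots\wedge\partial_g\|_v\le s^{O(1)}.\qedhere
\]
\end{proof}

\subsection{Large subalgebras}

All subalgebras contain the identity.

\begin{lemma}\label{lem:large}
Let $\Sc$ be a simple $\Q$-algebra, let $\Sc'$ be a semisimple subalgebra, and suppose that $\dim\Sc'\ge(1-1/k)\dim\Sc$ with $k\ge3$. Then there are a primitive central idempotent $f$ of $\Sc'$ and a number $r\ge1-1/k$ such that
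\begin{enumerate}[(1)]
\item $\dim fX=r\dim X$ for every finitely generated $\Sc$-module $X$;
\item $f\Sc'=f\Sc f$, and this algebra has dimension $r^2\dim\Sc$;
\item the degree of $f\Sc'$ is at least $k-1$ times that of any other simple component of $\Sc'$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $f_j$ be the primitive central idempotents of $\Sc'$. The ratio $r_j=\dim f_jX/\dim X$ does not depend on $X\neq0$, and $\sum r_j=1$. The simple algebra $f_j\Sc f_j$ has dimension $r_j^2\dim\Sc$ and degree $r_j\deg\Sc$. It is a free module over its simple subalgebra $f_j\Sc'$, as one sees by decomposing it with the matrix units of the latter. Let $i_j$ be its rank. Then
\[
1-1/k\le\sum_jr_j^2/i_j\le\max_j\,r_j/i_j.
\]
So some $j$ has $i_j=1$ and $r_j\ge1-1/k$. Every other $r_j$ is at most $1/k$, and the corresponding component has degree at most $(\deg\Sc)/k$.
\end{proof}

\subsubsection*{Application to endomorphism testing}
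Suppose that $R\supseteq\End_K^0(J)$ is a semisimple algebra of approximate endomorphisms. The $R$-linear maps $V\to t$ form a subspace close to the period $u$ of Lemma~\ref{lem:taut}. Theorem~\ref{thm:approx} forces the commutant of $R$ to be almost as large as $\CC$, and Lemma~\ref{lem:large} then leaves very little room between the two.

\section{Existing algorithms}\label{sec:old}

\subsection{Elliptic curves}
Cremona and Sutherland \cite{CS} recognize Hilbert class polynomials with a deterministic algorithm whose correctness assumes GRH, and with a Las Vegas algorithm whose running time is heuristically close to linear. For $g=1$ these are much faster than our algorithms. They use modular polynomials and class polynomials, for which no substitute of polynomial size is known when $g$ grows.

\subsection{Certification by correspondences and by Galois representations}
Bruin, Sijsling and Zotine \cite{BSZ} find approximate endomorphisms of arbitrary Jacobians by lattice reduction, as we do in Algorithm~\ref{alg:num}. Costa, Mascot, Sijsling and Voight \cite{CMSV} certify such an endomorphism by constructing a correspondence on $C\times C$. The degree of the correspondence grows with the norm of the endomorphism, for which the known bounds are exponential in $g$. They obtain upper bounds from Frobenius polynomials, and the sharpness of these bounds in general rests on the Mumford--Tate conjecture. Lombardo \cite{Lombardo} gives an unconditional procedure using torsion fields, and a practical one in genus $2$. To our knowledge none of these methods has a running time bound polynomial in $g$, even for CM Jacobians.

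\subsection{Transcendence estimates}
Masser and W\"ustholz \cite{MW}, and Gaudron and R\'emond \cite{GR,GR2}, bound the size of generators of the endomorphism ring. Gaudron \cite{Gaudron} gives explicit lower bounds for linear forms in abelian logarithms. Estimates of this type are well suited to fixed $g$, but their constants grow at least exponentially with the dimension. For example, the bound for $(\deg G_u)^{1/\dim G_u}$ in \cite[Th.~1.3]{GR} contains the factor $N^{2N+9}$. Interpolation determinants go back to Laurent \cite{Laurent}. They have recently been combined with geometric interpolation theorems to study ordinary logarithms \cite{Chudnovsky,LJZ}, with a different aim and with ineffective constants.

\section{Two new algorithms}

The first algorithm produces an algebra of approximate endomorphisms, and the second decides when that algebra is exact.

Consider pairs $(M,T)\in M_{2g}(\Q)\times M_g(K)$, acting on $V$ and $t$ in the bases of Proposition~\ref{prop:periods}. The \emph{defect} of a pair is $\delta(M,T)=T\Pi-\Pi M$. The pairs of defect zero form $\End^0_K(J)$. Write $M^\dagger$ for the adjoint of $M$ with respect to the intersection form. Let
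\[
\mathcal M=M_{2g}(\Z)\times M_g(\Z[\alpha])^2,
\]
a lattice of rank $\nu=4g^2+2dg^2$. A true endomorphism $\phi$ gives a triple $(M,T,T')$, where $T'$ is the matrix of $\phi^\dagger$ on $t$. By Proposition~\ref{prop:small} there is $b=s^{O(1)}$ such that $\End_K^0(J)$ is spanned by elements whose triples lie in $\mathcal M$ and have coordinate norm at most $2^{b-1}$. Let $c_2$ be a sufficiently large absolute constant.

\begin{algorithm}\label{alg:num}
Given $C/K$ and an integer $k\ge3$, compute a $\Q$-algebra $R$ of pairs $(M,T)$.
\end{algorithm}
\begin{enumerate}[\hspace{1em}1.]
\item Put $p=s^{c_2k}$. Compute a rational approximation $\tilde\delta$, with error of operator norm at most $1$, to the linear map $(M,T,T')\mapsto2^p\bigl(\delta(M,T),\delta(M^\dagger,T')\bigr)$ on $\mathcal M$.
\item Compute an LLL-reduced basis of $\mathcal M$ for the quadratic form $|x|^2+|\tilde\delta(x)|^2$.
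\item For each basis vector $(M,T,T')$ of length at most $2^{\nu+b}$, record the pairs $(M,T)$ and $(M^\dagger,T')$.
\item Return a basis of the $\Q$-algebra $R$ generated by the recorded pairs.
\end{enumerate}

\begin{theorem}\label{thm:num}
Algorithm~\ref{alg:num} runs in time $s^{O(k)}$. The algebra $R$ is semisimple, acts faithfully on $V$, and contains $\End^0_K(J)$. If $\CC'\subseteq\CC$ is its commutant in $\End(V)$, then
\begin{equation}\label{eq:key}
\dim e\CC'\ge(1-1/k)\dim e\CC
\end{equation}
for every central idempotent $e$ of $\End^0_K(J)$.
\end{theorem}
\begin{proof}
Call a quantity \emph{tiny} if it is at most $2^{-p}\exp(s^{O(1)})$. Here, and in the word ``small'', the implied constants do not depend on $p$.

\emph{Step 1: sizes.} Every lattice vector $x$ is a combination of reduced basis vectors of length at most $2^{\nu/2}$ times that of $x$, by \cite[(1.7) and the proof of (1.11)]{LLL}. Hence $R\supseteq\End^0_K(J)$. The recorded pairs are small and have tiny defect. The algebra $R$ has a basis of words of length at most $\nu$ in these pairs, which is found by repeatedly multiplying a partial basis by the generators. The running time follows from this, Proposition~\ref{prop:periods} and \cite{LLL}.

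The basis is small, and the identity $\delta(r_1r_2)=T_1\delta(r_2)+\delta(r_1)M_2$ for $r_i=(M_i,T_i)$ shows that its defects are tiny. So every small element of $R$ has tiny defect. The kernel of the action on $V$ is spanned by small pairs $(0,T)$. For these $T\Pi$ is tiny, so $T$ is tiny, and $T=0$ by Liouville's inequality. Thus $R$ acts faithfully, and we identify it with its image in $\End(V)$. Since this image has a small basis, the defect of any $M\in R\otimes\R$ is at most a tiny multiple of $\|M\|$.

\emph{Step 2: semisimplicity.} By construction $R$ is stable under $\dagger$. Let $I$ be the complex structure on $V\otimes\R$. The adjoint of $M$ for the Euclidean norm is $M^*=I^{-1}M^\dagger I$. For $M\in R$, the commutator $IM-MI$ is at most a tiny multiple of $\|M\|$. Hence $\tr(MM^\dagger)\ge\frac12\tr(MM^*)>0$ for $M\ne0$. If $M$ is in the radical, then $MM^\dagger$ is nilpotent, so $M=0$.

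\emph{Step 3: averaging.} Let $(r_i)$ be the basis of $R$, and let $(r_i^\vee)$ be its dual for the trace form of the regular representation. Then $\sum r_ir_i^\vee=1$, and
\[
\Av(X)=\sum_iT(r_i)\,X\,M(r_i^\vee)
\]
is a projector from $\Hom_\Q(V,t)$ onto $\Hom_R(V,t)$, given by a small matrix over $K$. The map $\Pi'=\Av(\Pi)$ differs from $\Pi$ by $\sum\delta(r_i)M(r_i^\vee)$, which is tiny. So $\Pi'$ is an $R$-linear isomorphism $V\otimes\R\to t$, and
\begin{equation}\label{eq:HomR}
\Hom_R(V,t)=\Pi'\circ(\CC'\otimes\R).
\end{equation}

\emph{Step 4: passage to a factor.} Let $e\neq0$ be a central idempotent of $\End^0_K(J)$. It is small by Proposition~\ref{prop:small}, so $ae\in\End_K(J)$ for a small integer $a>0$. Let $A=ae(J)$, with the restricted polarization. Then $\chi(A)$ is small, since $\Lambda_A=\Lambda\cap eV$. The periods of $A$ may all be exponentially long, so we pass to the principally polarized $Z$ given by Zarhin's trick. We identify $V_Z=(eV)^8$ and $t_Z=(et)^8$.

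The archimedean norms on $t_Z$ are those induced from $t^8$. The map $ae\colon J\to A$ acts on $et$ as multiplication by $a$, so the norm on $t_Z$ at a finite place $v$ is at most $|a|_v^{-1}$ times the norm from $t^8$. Thus a $K$-rational vector of $t_Z$ with small coordinates in $t^8$ has height $s^{O(1)}$. By (H1), $h_F(Z)\le s^{O(1)}$. By (H2), $V_Z$ has a basis of periods $\lambda_j$ of length $s^{O(1)}$. Their coordinates in $V^8$ are small, because $[\Lambda_Z:\Lambda_A^8]=\chi(A)^8$.

Put $G=Z^{2\dim Z}$ and $u=(\lambda_j)$. Every $X\in\Hom_R(V,t)$ commutes with $e$, so we may define
\[
W=\bigl\{(X^{\oplus8}\lambda_j)_j:X\in\Hom_R(V,t)\bigr\}\subseteq t_G.
\]
Taking for $X$ the images under $\Av$ of the elementary matrices shows that $W$ is spanned by $K$-rational vectors of height $s^{O(1)}$. Taking $X=\Pi'$ shows that $\dist(u,W)$ is tiny. By \eqref{eq:HomR}, $\dim_\C W=\frac12\dim e\CC'$.

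Theorem~\ref{thm:approx} therefore applies with some $B=s^{O(1)}$ independent of $p$, provided that $c_2$ is large. It gives a subvariety $H\supseteq G_u$, and so
\[
\dim W\ge(1-1/k)\dim H\ge(1-1/k)\dim G_u.
\]
Finally $\CC(Z)\cong\CC(A)=e\CC$, so $\dim G_u=\frac12\dim e\CC$ by Lemma~\ref{lem:taut}.
\end{proof}

\begin{algorithm}\label{alg:ring}
Given $C/K$, compute $\End_K(J)$.
\end{algorithm}
\noindent For $k=3,4,5,\dots$:
\begin{enumerate}[\hspace{1em}1.]
\item Compute $R$ by Algorithm~\ref{alg:num}, and its commutant $\CC'$ in $\End(V)$.
\item Decompose $\CC'$ into simple components. Let $n_{\max}$ and $n_{\min}$ be their largest and smallest degrees.
\item If $n_{\max}<(k-1)n_{\min}$, return a $\Z$-basis of $\{(M,T)\in R:M\in M_{2g}(\Z)\}$.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:ring}]
The decomposition in step 2 takes polynomial time \cite{FR}, so round $k$ takes time $s^{O(k)}$. Each simple component of $\CC'$ embeds in a simple component of $\CC$, so $n_{\max}\le n(J)$. The algorithm therefore stops at some $k\le n(J)+2$.

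Suppose that it stops at $k$. Let $e$ be a primitive central idempotent of $\CC$. The algebra $e\CC'$ is a quotient of $\CC'$, so its simple components are among those of $\CC'$. By \eqref{eq:key}, Lemma~\ref{lem:large} applies to $e\CC'\subseteq e\CC$. Part (3) of the lemma and the stopping condition show that $e\CC'$ has only one component, and part (2) gives $e\CC'=e\CC$.

So each simple component of $\CC$ is the isomorphic image of one component of $\CC'$. If the same component of $\CC'$ mapped onto both $e_1\CC$ and $e_2\CC$, then $e=e_1+e_2$ would satisfy $\dim e\CC'=\frac12\dim e\CC$, contrary to \eqref{eq:key}. Hence $\CC'=\CC$, and taking commutants gives $R=\End_K^0(J)$.

To decide whether $n(J)\le n$, run the rounds with $k\le n+2$. If the algorithm has not stopped, then $n(J)>n$. Otherwise $n(J)=n_{\max}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:CM}]
(a) Apply Theorem~\ref{thm:ring} with $n=1$. Suppose that $J$ has CM over $K$, and put $R=\End_K^0(J)$. The commutative algebra $\CC\otimes\R$ contains the complex structure $I$, so it preserves $U=\ker\Pi\subset V\otimes\C$. Since $\Hom_R(V,t)=\Pi\circ(\CC\otimes\R)$, the space $U$ is the common kernel of the elements of $\Hom_R(V,t)$. It can therefore be computed by linear algebra over $K$. Then $\End_{\Kbar}(J)=\{M\in M_{2g}(\Z):MU\subseteq U\}$.

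(b) Suppose first that $J_{\Kbar}$ is simple with CM by a field $E$. The Galois group acts on $E$ by automorphisms, so the field of definition $K'$ of the endomorphisms has degree at most $2g$ over $K$. It is the compositum of $K$ and the reflex field \cite[\S8.5, Prop.~30]{Shimura}. By Proposition~\ref{prop:small}, $E$ has a generator with a small matrix on $V$. The matrix $\sqrt{-1}\,I$ is the sum of the spectral projectors of this generator, with signs given by the CM type. So its entries have height $s^{O(1)}$ and generate the reflex field.

On arbitrary input, we approximate the entries of $\sqrt{-1}\,I$ using Proposition~\ref{prop:periods}. We try to recognize them by \cite{KLL} as algebraic numbers of degree at most $2gd$ within this height bound, and we adjoin them to $K$ one at a time. If recognition fails, or the degree over $K$ exceeds $2g$, the answer is no. Otherwise we apply (a) over the resulting field. The answer is yes if and only if $J$ has CM over that field and $\End_{\Kbar}(J)\otimes\Q$ is a field.

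(c) Let $A/\Q$ be simple, and suppose that $\End_\Q^0(A)$ has degree $a$ and dimension $a^2f$. Then $2\dim A=af\,n(A)$. The algebra acts on the $\Q$-rational tangent space, so $a^2f$ divides $\dim A$, and $2a$ divides $n(A)$. Hence $n(A)\le2$ if and only if $\End^0_\Q(A)$ is a field of degree $\dim A$. By Ribet \cite{Ribet} and Khare--Wintenberger \cite{KW}, this holds exactly when $A$ is a quotient of some $J_1(N)$. Oldforms supply arbitrary multiplicities. So $J$ is such a quotient if and only if $n(J)\le2$, and Theorem~\ref{thm:ring} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:simple}]
If $J$ is simple, then $\CC$ is a simple algebra. Run Algorithm~\ref{alg:num} with $k=3$, and let $f$ be the idempotent that Lemma~\ref{lem:large} gives for $\CC'\subseteq\CC$. The algebras $R$ and $\CC'$ have the same center, so $f$ is the unique primitive central idempotent of $R$ with $\dim fV>\frac12\dim V$. We can compute it by \cite{FR}. Then
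\[
fR=\End_{f\CC'}(fV)=\End_{f\CC f}(fV)\cong\End_\CC(V)=\End^0_K(J),
\]
where the isomorphism is the Morita equivalence between $\CC$ and $f\CC f$.

Now let $J_1,J_2$ be simple, and run Algorithm~\ref{alg:num} with $k=4$ on $J=J_1\times J_2$, so that $V=V_1\oplus V_2$. We claim that $J_1$ and $J_2$ are isogenous over $K$ if and only if some primitive central idempotent $f$ of $R$ has $\dim fV_i>\frac12\dim V_i$ for both $i$.

If they are isogenous, then $\CC$ is simple and the $V_i$ are $\CC$-modules, so Lemma~\ref{lem:large} provides $f$. If they are not, then $\CC=\CC_1\times\CC_2$. For each $i$, \eqref{eq:key} and the lemma give a component of $\CC'$ that occupies at least $\frac34$ of $V_i$ and has dimension at least $\frac9{16}\dim\CC_i$. If $f$ existed, both of these components would be $f\CC'$. We would then have
\[
\dim\CC'\le\dim\CC_1+\dim\CC_2-\dim f\CC'\le\tfrac{23}{32}\dim\CC,
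\]
which contradicts \eqref{eq:key} for $e=1$.
\end{proof}

\begin{remark}\label{rem:limits}
Algorithm~\ref{alg:ring} stops at $k=3$, whatever the value of $n(J)$, if the numerical algebra $R$ found in that round is simple. It runs beyond round $k$ only if $\CC'$ has two components whose degrees differ by a factor of at least $k-1$. The typical such case is an apparent elliptic factor of a Jacobian that otherwise has no extra endomorphisms. There our bound is $s^{O(g)}$. For the same reason, Theorem~\ref{thm:simple} assumes simplicity and does not test it, and it gives the algebra but not the order. Apart from Corollary~\ref{cor:CM}(a) and (b), our results give the geometric endomorphism ring only when all endomorphisms are defined over $K$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Ban} W. Banaszczyk, \emph{New bounds in some transference theorems in the geometry of numbers}, Math. Ann. \textbf{296} (1993), 625--635.

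\bibitem{Bost1} J.-B. Bost, \emph{P\'eriodes et isog\'enies des vari\'et\'es ab\'eliennes sur les corps de nombres}, S\'eminaire Bourbaki, Exp. 795, Ast\'erisque \textbf{237} (1996), 115--161.

\bibitem{Bost2} J.-B. Bost, \emph{Intrinsic heights of stable varieties and abelian varieties}, Duke Math. J. \textbf{82} (1996), 21--70.

\bibitem{BSZ} N. Bruin, J. Sijsling and A. Zotine, \emph{Numerical computation of endomorphism rings}, arXiv:1807.02605.

\bibitem{Chistov} A. L. Chistov, \emph{Polynomial complexity of the Newton--Puiseux algorithm}, Lecture Notes in Comput. Sci. \textbf{233}, Springer, 1986, 247--255.

\bibitem{Chudnovsky} G. V. Chudnovsky, \emph{Linear forms in logarithms of rational numbers: an ineffective measure with the best possible exponent}, arXiv:2611.30820.

\bibitem{CMSV} E. Costa, N. Mascot, J. Sijsling and J. Voight, \emph{Rigorous computation of the endomorphism ring of a Jacobian}, Math. Comp. \textbf{88} (2019), 1303--1339.

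\bibitem{CE} J.-M. Couveignes and B. Edixhoven, \emph{Approximate computations with modular curves}, arXiv:1205.5896.

\bibitem{CS} J. E. Cremona and A. V. Sutherland, \emph{Computing the endomorphism ring of an elliptic curve over a number field}, arXiv preprint, 2023.

\bibitem{Faltings} G. Faltings, \emph{Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. \textbf{73} (1983), 349--366.

\bibitem{FN} S. Fischler and M. Nakamaye, \emph{Seshadri constants and interpolation on commutative algebraic groups}, arXiv:1205.4088.

\bibitem{FR} K. Friedl and L. R\'onyai, \emph{Polynomial time solutions of some problems in computational algebra}, Proc. 17th ACM STOC (1985), 153--162.

\bibitem{Gaudron} \'E. Gaudron, \emph{Formes lin\'eaires de logarithmes effectives sur les vari\'et\'es ab\'eliennes}, Ann. Sci. \'Ecole Norm. Sup. \textbf{39} (2006), 699--773.

\bibitem{GR} \'E. Gaudron and G. R\'emond, \emph{Th\'eor\`eme des p\'eriodes et degr\'es minimaux d'isog\'enies}, Comment. Math. Helv. \textbf{89} (2014), 343--403; arXiv:1105.1230.

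\bibitem{GR2} \'E. Gaudron and G. R\'emond, \emph{Polarisations et isog\'enies}, Duke Math. J. \textbf{163} (2014), 2057--2108.

\bibitem{KLL} R. Kannan, A. K. Lenstra and L. Lov\'asz, \emph{Polynomial factorization and nonrandomness of bits of algebraic and some transcendental numbers}, Math. Comp. \textbf{50} (1988), 235--250.

\bibitem{KW} C. Khare and J.-P. Wintenberger, \emph{Serre's modularity conjecture (I), (II)}, Invent. Math. \textbf{178} (2009), 485--586.

\bibitem{Laurent} M. Laurent, \emph{Linear forms in two logarithms and interpolation determinants}, Acta Arith. \textbf{66} (1994), 181--199.

\bibitem{Laz} R. Lazarsfeld, \emph{Positivity in algebraic geometry I, II}, Springer, 2004.

\bibitem{LLL} A. K. Lenstra, H. W. Lenstra and L. Lov\'asz, \emph{Factoring polynomials with rational coefficients}, Math. Ann. \textbf{261} (1982), 515--534.

\bibitem{LJZ} J. Liu, K. Jiang and P. Zhang, \emph{Irrationality exponents of logarithms of positive rational numbers}, arXiv:2610.10192.

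\bibitem{Lombardo} D. Lombardo, \emph{Computing the geometric endomorphism ring of a genus-2 Jacobian}, Math. Comp. \textbf{88} (2019), 889--929.

\bibitem{MW} D. Masser and G. W\"ustholz, \emph{Endomorphism estimates for abelian varieties}, Math. Z. \textbf{215} (1994), 641--653.

\bibitem{Milne} J. S. Milne, \emph{Abelian varieties}, in Arithmetic geometry, Springer, 1986, 103--150.

\bibitem{Nakamaye} M. Nakamaye, \emph{Seshadri constants on abelian varieties}, Amer. J. Math. \textbf{118} (1996), 621--635.

\bibitem{Pazuki} F. Pazuki, \emph{Theta height and Faltings height}, arXiv:0907.1458.

\bibitem{PW} P. Philippon and M. Waldschmidt, \emph{Formes lin\'eaires de logarithmes sur les groupes alg\'ebriques commutatifs}, Illinois J. Math. \textbf{32} (1988), 281--314.

\bibitem{Ribet} K. A. Ribet, \emph{Abelian varieties over $\Q$ and modular forms}, in Modular curves and abelian varieties, Progr. Math. \textbf{224}, Birkh\"auser, 2004, 241--261.

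\bibitem{Shimura} G. Shimura, \emph{Abelian varieties with complex multiplication and modular functions}, Princeton University Press, 1998.

\bibitem{Walsh} P. G. Walsh, \emph{A polynomial-time complexity bound for the computation of the singular part of a Puiseux expansion of an algebraic function}, Math. Comp. \textbf{69} (2000), 1167--1182.

\end{thebibliography}

\end{document}
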